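# A universal systolic bound of 11/6 for 2-complexes, and Pu's inequality for groups that are not virtually free

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $X$ be a finite connected 2-complex. Its systolic ratio $\mathrm{SR}(X)$ is the supremum of $\mathrm{sys}^2/\mathrm{area}$ over piecewise flat metrics, where $\mathrm{sys}$ is the least length of a noncontractible loop. Piecewise Riemannian metrics give the same supremum, by approximation. The complex is *unfree* if $\pi_1X$ is not free.

The known bounds valid for all unfree complexes are as follows.

| Bound on $\mathrm{SR}(X)$ | Source |
|---|---|
| $10^4$ | Gromov [Gr] |
| $12$ | Katz–Rudyak–Sabourau [KRS] |
| $16/\pi$ | Rudyak–Sabourau [RS] |
| $4$ | Katz–Katz–Sabourau–Shnider–Weinberger [K+]; see also Nabutovsky [Na] |

Borghini [Bo], building on Guth [Gu], proved $\mathrm{SR}(X)\le2$ when some subgroup of $\pi_1X$ has two degree-one mod 2 classes with nonzero cup product. Question 1.5 of [KRS] asks whether every unfree complex satisfies Pu's inequality $\mathrm{SR}(X)\le\pi/2$, which is sharp for $\mathbb{RP}^2$.

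**Theorem A.** *Every finite connected unfree 2-complex satisfies*
$$\mathrm{SR}(X)\le\frac{144}{49+3\pi^2}=1.8318\ldots<\frac{11}{6}.$$

**Theorem B.** *If $\pi_1X$ is not virtually free, then*
$$\mathrm{SR}(X)\le\frac{32}{21}=1.5238\ldots<\frac\pi2 .$$
*In particular, Pu's inequality holds for every unfree 2-complex with torsion-free fundamental group.*

Theorem A more than halves the universal bound, and it improves Borghini's bound without his hypothesis. Theorem B answers the question of [KRS] except for virtually free groups with torsion. For those groups I obtain only Theorem A, and the question remains open.

The method also applies to Gromov's filling area problem, where the conjectured bound is $2\pi$.

**Theorem C.** *A compact connected Riemannian surface, orientable or not, whose boundary is an isometrically embedded circle of length $2\pi$ has area at least $\frac{13+3\pi^2}{72}\pi^2>5.84$.*

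The previous bounds for arbitrary topology are $14\zeta(3)/\pi\approx5.357$ (Chen–Li–Zhong [CLZ]) and $11\pi^2/20\approx5.428$ (Züst [Zu]).

**Origin of the ideas.** Estimating areas of balls by the coarea formula is classical [Gr, §5]. The overlapping balls of Section 3 are modelled on Gołąb's inscribed-hexagon proof that the unit circle of a normed plane has length at least 6. The constant $3/4$ they produce is Gromov's constant for aspherical surfaces [Gr, §5.2]. Comparing an almost minimal separating set with metric spheres is the method of Guth [Gu], Papasoglu [Pa] and Nabutovsky [Na].

**Quoted results.** Below, $G$ is a finitely generated group. Finite groups count as virtually free and virtually cyclic.

- **(G1)** If $G$ is torsion-free and virtually free, it is free [St].
- **(G2)** If $G$ is quasi-isometric to a tree, it is virtually free (see [An]). If it is quasi-isometric to $\mathbb R$, it is virtually cyclic.
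- **(G3)** A geodesic space is quasi-isometric to a tree if there is $\Delta$ such that any two points have a midpoint lying at distance less than $\Delta$ from every path joining them [Ma, Theorem 4.6].
- **(G4)** If $H^2(G;M)=0$ for every $\mathbb QG$-module $M$, then $G$ is virtually free [Du].

## 2. The core of a complex

Fix a piecewise flat metric with $\mathrm{sys}=1$. Let $G=\pi_1X$, and let $(\tilde X,d)$ be the universal cover. Then $d(x,gx)\ge1$ for $g\neq1$. Write $B(x,r)$ for open balls in $\tilde X$, $S(x,r)$ for spheres, and $|\cdot|$ for length. The original 2-simplices are called *faces*, and $\tilde X^{(1)}$ is the original 1-skeleton.

A set or function is *tame* if it is semialgebraic on each simplex. Shortest paths of bounded length are polygonal with boundedly many segments [BH, Chapter I.7]. Hence $d$ is semialgebraic on each product of simplices (compare [KRS, §6]).

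Finitely many tame subsets of a finite complex can be triangulated simultaneously, compatibly with its simplices [BCR, §9.2]. We call the result a *subdivision*, and its cells *vertices*, *edges* and *triangles*. For invariant sets we subdivide the quotient and lift.

A radius $r$ is *generic* for $x$ if $S(x,r)$ has dimension at most 1 and meets $\tilde X^{(1)}$ in a finite set. All but countably many radii are generic. Since $B(x,1/2)$ injects into $X$, the coarea formula gives
$$\int_0^{1/2}\Big(\int_{S(x,r)}w\Big)\,dr\le\int_Xw \tag{1}$$
for every $G$-invariant function $w\ge0$ that is constant on open simplices.

Fix a field $k$. Let $\tilde Y\subset\tilde X$ be the union of the closed faces that have nonzero coefficient in some locally finite (possibly infinite) simplicial 2-cycle over $k$. This set is $G$-invariant. We call $Y=\tilde Y/G$ the **core** of $X$.

Put $\omega=1$ on $\tilde Y$ and $\omega=2$ elsewhere. Define the weighted length of a graph $A$, and the weighted area of $X$, by
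$$\|A\|=\int_A\omega,\qquad W=\int_X\omega=2\,\mathrm{area}(X)-\mathrm{area}(Y).$$

**Proposition 1.** *For every field $k$:*

*(a) if $G$ is not virtually free, then $W\ge3/4$;*

*(b) if $G$ has torsion, then $W\ge\kappa:=(13+3\pi^2)/72$.*

**Proposition 2.** *If $G$ has an element of prime order $p$ and $k=\mathbb F_p$, then $\mathrm{area}(Y)\ge1/2$.*

**Proposition 3.** *If $G$ is not virtually free and $k=\mathbb Q$, then $\mathrm{area}(Y)\ge9/16$.*

**Proof of Theorems A and B.** We have $\mathrm{area}(X)=\frac12(W+\mathrm{area}(Y))$. If $G$ is not virtually free, this is at least $\frac12(\frac34+\frac9{16})=\frac{21}{32}$. If $G$ is virtually free but not free, it has torsion by (G1). Then $\mathrm{area}(X)\ge\frac12(\kappa+\frac12)=\frac{49+3\pi^2}{144}$. ∎

## 3. Chains of balls: proof of Proposition 1

**Lemma 4.** *Let $U\subset\tilde X$ be a bounded tame open set whose frontier $\operatorname{Fr}U$ has dimension at most 1 and meets $\tilde X^{(1)}$ in a finite set. Let $a,b\in\operatorname{Fr}U$ be distinct. Suppose there is a polygonal path $\alpha$ from $a$ to $b$ with interior in $U$, and a polygonal path $\beta$ from $b$ to $a$ with interior outside $\overline U$.*

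*If $\varphi$ is continuous and tame, and its arclength derivative along $\operatorname{Fr}U$ has absolute value at most 1 almost everywhere, then*
$$\|\operatorname{Fr}U\|\ge2|\varphi(a)-\varphi(b)|.$$

*Proof.* Subdivide a large finite subcomplex compatibly with $U,\alpha,\beta$. Let $E\subset\operatorname{Fr}U$ be the union of the edges adjacent both to a triangle in $U$ and to a triangle outside $U$. Each such edge lies inside a face, so it has exactly two adjacent triangles. For a 2-chain $c$, let $c_U$ be its restriction to the triangles in $U$.

Since $\tilde X$ is simply connected, $\alpha+\beta=\partial D$ for a finite chain $D$. The chain $\partial D_U-\alpha$ is supported on $E$ and has boundary $a-b$. Thus $a$ and $b$ lie in the same component of $E$.

Cut $E$ into finitely many edges on which $\varphi$ is constant or strictly monotone. Let $v$ lie between $\varphi(a)$ and $\varphi(b)$ and not be the value at a vertex. The edges crossing the level $\varphi=v$ form a nonempty edge cut of $E$.

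Suppose this cut is a single edge $e$, lying in the face $\sigma$. Then every 1-cycle on $E$ has coefficient zero on $e$. For every locally finite 2-cycle $z$, the chain $\partial z_U$ is a 1-cycle on $E$ with coefficient $\pm z(\sigma)$ on $e$. So $\sigma\not\subset\tilde Y$, and $\omega=2$ in the interior of $e$.

In all cases, therefore, $\sum_{y\in E,\ \varphi(y)=v}\omega(y)\ge2$. Integrating over $v$ proves the lemma. ∎

**Lemma 5.** *Let $0<\rho\le r$ and $m\ge1$, and let $\gamma:[-r,r+m\rho]\to\tilde X$ be a unit-speed shortest path. Put*
$$(t_0,r_0)=(0,r),\qquad (t_i,r_i)=(r+(i-1)\rho,\ \rho)\quad(1\le i\le m).$$
*Let $B_i$ and $S_i$ be the ball and sphere with centre $\gamma(t_i)$ and radius $r_i$. Suppose the radii are generic, and the ends of $\gamma$ are joined by a polygonal path whose interior avoids every $B_i\cup S_i$. Then*
$$\sum_{i=0}^m\|S_i\|\ge4r+6m\rho .$$

*Proof.* Put $U=\bigcup B_i$, and $U_i=B_{i-1}\cap B_i$ for $1\le i\le m$. We claim that, pointwise,
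$$\mathbf 1_{\operatorname{Fr}U}+\sum_{i=1}^m\mathbf 1_{\operatorname{Fr}U_i}\le\sum_{i=0}^m\mathbf 1_{S_i}.\tag{2}$$
The left side vanishes off the spheres. Suppose $y\notin U$ lies on $n\ge1$ spheres. Then $y\in\operatorname{Fr}U_i$ forces $y\in S_{i-1}\cap S_i$, which happens for at most $n-1$ indices $i$.

Now suppose $y\in B_j$, so $y\notin\operatorname{Fr}U$. For $|i-j|\ge2$ we have $|t_i-t_j|\ge r_i+r_j$, so $y\notin B_i\cup S_i$. Hence $y$ can lie only on $\operatorname{Fr}U_j$ and $\operatorname{Fr}U_{j+1}$. These force $y\in S_{j-1}$ and $y\in S_{j+1}$, respectively. This proves (2).

Lemma 4 with $\varphi=d(\gamma(-r),\cdot)$ gives $\|\operatorname{Fr}U\|\ge2(2r+m\rho)$.

The path $\gamma$ meets $U_i$ in $\gamma((t_i-\rho,t_i))$. The rest of $\gamma$, together with the given path, joins the ends of this arc outside $\overline{U_i}$. Take
$$\varphi=d(\gamma(t_{i-1}),\cdot)-d(\gamma(t_i),\cdot).$$
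Since $\operatorname{Fr}U_i\subset S_{i-1}\cup S_i$, the frontier splits into arcs on which one of the two terms is constant. So $\varphi$ satisfies the hypothesis of Lemma 4. Its values at $\gamma(t_i-\rho)$ and $\gamma(t_i)$ are $r_{i-1}-2\rho$ and $r_{i-1}$. Thus $\|\operatorname{Fr}U_i\|\ge4\rho$. Now add these bounds and use (2). ∎

We will average Lemma 5 along a path $\gamma$. By Fubini's theorem, for almost every $r$, the radius $r$ is generic for $\gamma(t)$ for almost every $t$.

**Proof of Proposition 1(a).** Fix $m$ and $N$. By (G2), $\tilde X$ is not quasi-isometric to a tree. By (G3), there is a unit-speed shortest path $\gamma$, with midpoint $\gamma(0)$, whose ends are joined by a polygonal path outside $B(\gamma(0),N+m+2)$.

Lemma 5 with $\rho=r$ gives
$$\sum_{i=0}^m\|S(\gamma(t+ir),r)\|\ge(4+6m)r$$
for almost all $(t,r)\in[0,N]\times(0,1/2)$. Integrate over this rectangle. By (1), each term on the left contributes at most $(N+m)W$. Hence
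$$(m+1)(N+m)W\ge N(4+6m)/8 .$$
Let $N\to\infty$ and then $m\to\infty$. ∎

**Proof of Proposition 1(b).** Let $H\le G$ have prime order $p$. Choose $y\in\tilde X$ and $\tau\in H\setminus\{1\}$ minimizing $\lambda=d(y,\tau y)$. The minimum exists because $X$ is compact, and $\lambda\ge1$.

The translates of a shortest path from $y$ to $\tau y$ form a unit-speed loop $\gamma:\mathbb R/p\lambda\mathbb Z\to\tilde X$ with $\gamma(t+\lambda)=\tau\gamma(t)$. By minimality of $\lambda$, every subarc of length $\lambda$ is a shortest path.

If $t$ and $t'$ have cyclic distance greater than $\lambda/2$, write $t'=t+j\lambda+\theta$ with $|\theta|\le\lambda/2$ and $p\nmid j$. Then $d(\gamma(t),\gamma(t'))\ge\lambda-|\theta|\ge1/2$. So for $r<1/2$, the closed $r$-ball about $\gamma(t)$ meets the loop exactly at the parameters $[t-r,t+r]$.

Lemma 5 therefore applies to any subarc of length at most 1, with the rest of the loop as the return path. Let $s(r)$ be the mean over $t$ of $\|S(\gamma(t),r)\|$, and put $e(r)=s(r)-4r$. For $r$ and $\rho$ outside a null set of radii, we get
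$$e(r)+m\,e(\rho)\ge2m\rho\qquad\text{whenever }\rho\le r\text{ and }2r+m\rho\le1.\tag{3}$$

Taking $m=1$ and $\rho=1-2r$ gives
$$\int_{1/3}^{1/2}e+\frac12\int_0^{1/3}e=\int_{1/3}^{1/2}\big(e(r)+e(1-2r)\big)\,dr\ge\frac1{18}.$$

Next take $\rho=r$ and $m=n-1$, where $n\ge2$ and $r\le1/(n+1)$. This gives
$$e(r)\ge2r\Big(1-\frac1n\Big)=2r\sum_{j=2}^n\frac1{j(j-1)}.$$
Using the largest admissible $n$ for each $r$,
$$\int_0^{1/3}e\ge\sum_{j\ge2}\frac1{j(j-1)(j+1)^2}=\frac{\pi^2}{12}-\frac34 .$$
The sum is evaluated by writing its terms as $\frac1{4(j-1)}-\frac1j+\frac3{4(j+1)}+\frac1{2(j+1)^2}$. Finally, by (1),
$$W\ge\int_0^{1/2}s\ge\frac12+\frac1{18}+\frac12\Big(\frac{\pi^2}{12}-\frac34\Big)=\kappa.\qquad∎$$

## 4. Almost minimal colourings

Let $\Gamma\le G$, and let $Z\subset\tilde X$ be a $\Gamma$-invariant union of closed faces with $Z/\Gamma$ compact. A *colouring* consists of an invariant subdivision of $Z$ and an equivariant map $u$ from its triangles to $\Gamma$. We require that triangles sharing an edge contained in $\tilde X^{(1)}$ have the same colour.

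Colourings exist. Colour the original vertices equivariantly, and give each barycentric triangle the colour of the original vertex it contains.

A *wall* is an edge between triangles of different colours. It lies inside a face, so it has exactly two sides and two colours. Given a left-invariant metric $q$ on $\Gamma$, the *weight* of a wall is the $q$-distance between its colours. Other edges have weight 0. The *cost* of a colouring is the sum of weight times length over the $\Gamma$-orbits of walls. A colouring is *$\varepsilon$-minimal* if its cost is within $\varepsilon$ of the infimum.

We use one comparison move. Let $r<1/2$ be generic for $x$, with $S(x,r)$ meeting the walls in a finite set. This holds for almost every $r$. Given $g\in J\subset\Gamma$, give colour $g$ to everything in $B(x,r)\cap Z$ whose colour lies in $J$, and do the same equivariantly in the translates of the ball.

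The closed translates are disjoint, so the result is a colouring. Walls in the ball with both colours in $J$ disappear. New walls appear only on the part of $S(x,r)\cap Z$ coloured by $J\setminus\{g\}$, and on its translates.

## 5. Proof of Proposition 2

Let $\tau\in G$ have order $p$, and identify $H=\langle\tau\rangle$ with $\mathbb Z/p\subset\mathbb R/p\mathbb Z$. Choose an edge path $\eta$ from a vertex $v$ to $\tau v$. Write $\sum_{i=0}^{p-1}\tau^i\eta=\partial D$, with $D$ a finite integral simplicial chain. Then $z=\sum_i\tau^iD$ is a cycle mod $p$. Let $Z\subset\tilde Y$ be its support mod $p$.

**Step 1. There is no continuous $f:Z\to\mathbb R/p\mathbb Z$ with $f(\tau y)=f(y)+1$.**

Such a map would extend equivariantly over $Z\cup\tilde X^{(1)}$. The cochain $c(\sigma)=\deg(f|_{\partial\sigma})$ is $H$-invariant and vanishes on the faces of $Z$. Summing over representatives of the $H$-orbits of faces gives
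$$c(D)=\sum c(\sigma)z(\sigma)\equiv0\pmod p.$$
On the other hand, a real lift of $f$ increases by the same amount $1+pn$ along each $\tau^i\eta$, for some integer $n$. So $c(D)=\deg(f|_{\partial D})=1+pn$, a contradiction.

Now take $\Gamma=H$, and let $q$ be the distance in $\mathbb R/p\mathbb Z$. Choose an $\varepsilon$-minimal colouring of $Z$, subdivided so that edges have diameter less than $\varepsilon$. Put $R=1/2-\varepsilon$. For a set $V$ of vertices, let $\operatorname{cut}(V)$ be the total weight of the edges with exactly one end in $V$.

**Step 2. There is a vertex $x$ such that, for all $0<r<R$, the set of vertices in $B(x,r)$ has cut at least $p$.**

Suppose not. Then every vertex $x$ lies in a vertex set $V_x\subset B(x,R)$ with cut less than $p$. The set $V_x$ is disjoint from its nontrivial translates and is joined to them by no edge. So each subset of $V_x$ has the same cut as its image in the quotient graph.

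Consider covers of the vertex set of the quotient graph by sets of cut less than $p$, each contained in the image of some $V_x$. Choose one minimizing the sum of the cardinalities. We use the standard uncrossing inequality, which can be checked edge by edge:
$$\operatorname{cut}(A\setminus A')+\operatorname{cut}(A'\setminus A)\le\operatorname{cut}(A)+\operatorname{cut}(A').$$
If two members $A,A'$ met, one of them could be replaced by its difference with the other. So the cover is a partition. Lifting it, we partition the vertices of $Z$ into sets $V$ of cut less than $p$, permuted freely by $H$.

The *dual* of an edge is the union of the segments from its midpoint to the barycentres of the adjacent triangles. Define an equivariant map $f$ from the union of the duals to $\mathbb R/p\mathbb Z$ as follows. Send each barycentre to its colour, send the dual of a wall along a shortest arc, and let $f$ be constant on every other dual.

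Let $N(V)$ be the union of the closed barycentric stars of the vertices in $V$. These sets cover $Z$. The set $N(V)$ meets the others exactly in the union $P(V)$ of the duals of the edges leaving $V$.

The set $f(P(V))$ has length at most $\operatorname{cut}(V)<p$, so it misses a point of the circle. By Tietze's theorem, $f|_{P(V)}$ extends over $N(V)$. Extend for one $V$ in each orbit and translate. The resulting map on $Z$ contradicts Step 1.

**Step 3. The area estimate.**

Every edge with exactly one end in $B(x,t)$ meets $S(x,t)$. Integrating Step 2 over $0<t<r$ shows that the total of weight times length of the walls in $B(x,r)$ is at least $pr$.

Recolour the whole ball with one colour $g$. For almost every $r<R$, minimality gives
$$pr\le\int_{S(x,r)\cap Z}q(u,g)+\varepsilon .$$
The mean of $q(u,g)$ over $g\in\mathbb Z/p$ is $\lfloor p^2/4\rfloor/p\le p/4$. Hence $|S(x,r)\cap Z|\ge4r-2\varepsilon$. By (1), $\mathrm{area}(Y)\ge2R^2-\varepsilon$. Let $\varepsilon\to0$. ∎

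## 6. Proof of Proposition 3

Take $\Gamma=G$ and $Z=\tilde Y$, and let all nonzero $q$-distances equal 1. Fix an $\varepsilon$-minimal colouring. Let $\Lambda$ be the graph formed by the walls and all vertices of the subdivision.

**Step 1. Some component $C$ of $\Lambda$ has a stabilizer that is not virtually cyclic.**

Let $M$ be a $\mathbb QG$-module. We first show that $H^2(G;M)\to H^2(Y;M)$ is injective. The map $H^2(G;M)\to H^2(X;M)$ is injective, because a $K(G,1)$ is obtained from $X$ by adding cells of dimension at least 3.

Let $\sigma$ be a face outside $\tilde Y$. Locally finite 2-chains form the dual space of the finitely supported 2-cochains, and the cycles are the annihilator of the coboundaries of finitely supported 1-cochains. Every cycle vanishes on the indicator cochain $\mathbf 1_\sigma$. Hence $\mathbf 1_\sigma=\delta\psi$ for a finitely supported rational 1-cochain $\psi$.

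For $m\in M$, consider the equivariant cochain $e\mapsto\sum_g\psi(g^{-1}e)\,gm$. Its coboundary is supported on the orbit of $\sigma$ and has value $m$ on $\sigma$. So every equivariant 2-cochain vanishing on $\tilde Y$ is an equivariant coboundary. Thus $H^2(X;M)\to H^2(Y;M)$ is injective too.

Now suppose that all components of $\Lambda$ have virtually cyclic stabilizers. Cover $\tilde Y$ by the components of $\tilde Y\setminus\Lambda$ and the components of an invariant open regular neighbourhood of $\Lambda$. Components of the first kind have a single colour, so their stabilizers are trivial. The nerve of this cover is therefore a bipartite $G$-graph $\Theta$ with trivial edge stabilizers and virtually cyclic vertex stabilizers.

An invariant partition of unity gives an equivariant map $\tilde Y\to\Theta$. So $H^2(G;M)\to H^2(Y;M)$ factors through $H^2(\Theta\times_GEG;M)$. There is an exact Mayer–Vietoris sequence, with products over orbit representatives:
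$$\prod_eH^1(G_e;M)\to H^2(\Theta\times_GEG;M)\to\prod_vH^2(G_v;M).$$
The left term is zero. The right term is zero by transfer, since each $G_v$ has a finite-index subgroup that is trivial or infinite cyclic. Hence $H^2(G;M)=0$ for all $M$. By (G4), $G$ is virtually free, a contradiction.

**Step 2. A minimal tripod.**

Give $C$ its intrinsic length metric $d_C\ge d$. We claim that there are unit-speed shortest paths $\alpha_1,\alpha_2,\alpha_3:[0,1]\to C$, starting at a common point $x$, such that
$$\sum_id_C(y,\alpha_i(t_i))\ge t_1+t_2+t_3\qquad(y\in C,\ t_i\in[0,1]).\tag{4}$$

The stabilizer of $C$ is infinite and acts properly and cocompactly on $C$. So $C$ contains a bi-infinite geodesic $A$. By (G2), it contains points arbitrarily far from $A$.

Given $n\ge2$, choose $p_3$ at distance $h>2n+2$ from $A$, with nearest point $o\in A$. Let $p_1,p_2\in A$ be the two points at distance $n$ from $o$. Let $x$ minimize
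$$F(y)=\sum_id_C(y,p_i)+\frac2{n-1}\,d_C(y,o).$$
We have $F(o)=2n+h$. Within distance 1 of $p_1$ or $p_2$, we have $F\ge2n+(h-1)+2$. Within distance 1 of $p_3$, we have $F\ge2(h-1)$. Both bounds exceed $F(o)$, so $d_C(x,p_i)>1$ for all $i$.

Let $\alpha_i$ be the initial unit segment of a shortest path from $x$ to $p_i$. Then
$$\sum_id_C(y,\alpha_i(t_i))\ge\sum_i\big(d_C(y,p_i)-d_C(x,p_i)+t_i\big)\ge\sum_it_i-\frac2{n-1}\,d_C(x,y).$$
Translate $x$ into a fixed compact set and let $n\to\infty$. The Arzelà–Ascoli theorem gives (4).

Subgraphs below may end inside edges. A connected graph containing three given points contains a possibly degenerate tripod spanning them. So (4) has two consequences for a connected subgraph $Q\subset C$.

- **(T1)** If $Q$ contains $\alpha_1(t_1),\alpha_2(t_2),\alpha_3(t_3)$, then $|Q|\ge t_1+t_2+t_3$.
- **(T2)** If $Q$ contains $\alpha_i(s)$ and $\alpha_j(t)$ with $i\ne j$, then $|Q|\ge\max(s,t)$.

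For (T2), apply (T1) to $Q\cup\alpha_i([0,s])$ with third point $x$, and then exchange $i$ and $j$. In particular, the three paths meet only at $x$.

**Step 3. Conservation of colours.**

Let $V\subset C$ be a compact connected subgraph, not a point, whose frontier in $C$ consists of interior points $y_1,\dots,y_n$ of walls. We claim that each of the two colours at $y_i$ also occurs at some $y_j$ with $j\neq i$.

Let $g$ be a colour at $y_i$. By the definition of the core, some locally finite cycle $z$ is nonzero on the face containing $y_i$, and $z$ is supported in $\tilde Y$. Restrict $z$ to the triangles of colour $g$ and take the boundary. The result is a locally finite 1-cycle, supported on walls having colour $g$, and nonzero at $y_i$. Its total flux out of $V$ is zero, which proves the claim.

In particular:

- **(C2)** If $n=2$, the two frontier points have the same pair of colours.
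- **(C3)** If $n=3$, at most three colours occur at the three frontier points.

**Step 4. Consequences of minimality.**

Fix $r<1/2$ for which the comparison move at $x$ is allowed. Let $L=|S(x,r)\cap\tilde Y|$, and let $L_g$ be the length of the part with colour $g$. Let $\ell_J$ be the length in $B(x,r)$ of the walls with both colours in $J$. The comparison move gives
$$\ell_J\le\sum_{g\in J}L_g-\max_{g\in J}L_g+\varepsilon.$$
With $\mu=\max_{g\in G}L_g+\varepsilon$, it follows that
$$\ell_G+\mu\le L+2\varepsilon,\qquad \ell_J\le\mu\ \text{ if }\#J\le2,\qquad\ell_J\le2\mu\ \text{ if }\#J\le3.\tag{5}$$

**Step 5. We have $\ell_G+\mu\ge9r/2$.**

Let $K$ be the closed $d_C$-ball of radius $r$ about $x$. Let $T\subset K$ be the union of the three *legs* $\alpha_i([0,r])$; the point $x$ belongs to all three. A *piece* is the closure of a component of $K\setminus T$. There are finitely many pieces, and each meets $T$ in a nonempty finite set. Since $\ell_G\ge|K|=3r+\sum_Q|Q|$, it suffices to prove
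$$\sum_Q|Q|+\mu\ge\frac{3r}2 .\tag{6}$$

Call a piece *outer* if it contains a point at $d_C$-distance $r$ from $x$, and *inner* otherwise. An outer piece containing $\alpha_i(t)$ has length at least $r-t$.

The *shadow* of a piece $Q$ is the smallest subtree of $T$ containing $Q\cap T$. It meets each leg in length at most $|Q|$. This follows from (T2) if $Q$ meets several legs, and otherwise from the fact that the legs are shortest paths. The whole shadow has length at most $2|Q|$: if $Q$ meets at most two legs, use the preceding bound, and if it meets all three, use (T1).

Call $\alpha_i(t)$, with $0<t<r$, *free* if it is not a vertex of $C$ and lies in the shadow of no inner piece.

Let $T'\subset T$ be the subtree spanned either by two free points on one leg, or by three free points on three different legs. Suppose no outer piece meets $T'$. The shadow of any piece meeting $T'$ is connected and avoids the free endpoints of $T'$, so it lies in $T'$. Hence the union of $T'$ and these pieces has exactly the endpoints of $T'$ as its frontier in $C$. Thus (C2) or (C3) applies to those endpoints.

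*Case 1: no outer piece meets all three legs.* Let $a_i>0$ be the least $t$ such that $\alpha_i(t)$ lies in an outer piece, or $a_i=r$ if there is none. Each outer piece meets at most two legs, so
$$\sum_i(r-a_i)\le2\sum_{Q\text{ outer}}|Q|.$$

Let $f_i$ be the length of the set of free points in $\alpha_i((0,a_i))$. By (C2), these points all have the same pair of colours, so $f_i\le\mu$ by (5). If all three $f_i$ are positive, (C3) shows that the three pairs involve at most three colours, so $f_1+f_2+f_3\le2\mu$ by (5). The same bound holds if some $f_i$ is zero.

Up to a finite set, the non-free points are covered by shadows of inner pieces. Therefore
$$\sum_ia_i\le2\mu+2\sum_{Q\text{ inner}}|Q|.$$
Adding the two displayed inequalities gives (6).

*Case 2: some outer piece $Q_0$ meets all three legs.* Let $b_i$ be the largest $t$ with $\alpha_i(t)\in Q_0$, and say $b=b_1$ is the least of the three. Then $|Q_0|\ge3b$ by (T1), and $|Q_0|\ge r-b$. Averaging gives $|Q_0|\ge r/2+b$.

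Let $a$ be the least $t>b$ such that $\alpha_1(t)$ lies in an outer piece, or $a=r$ if there is none. Such a piece differs from $Q_0$ and has length at least $r-a$.

By (C2) and (5), the free points of $\alpha_1((b,a))$ have total length at most $\mu$. The remaining points of that arc have total length at most $\sum_{Q\text{ inner}}|Q|$. Hence
$$r-b\le\mu+\sum_{Q\ne Q_0}|Q|.$$
Adding $r/2+b\le|Q_0|$ gives (6).

**Conclusion.** By (5) and Step 5, $|S(x,r)\cap\tilde Y|\ge9r/2-2\varepsilon$ for almost every $r<1/2$. By (1), $\mathrm{area}(Y)\ge9/16-\varepsilon$. Let $\varepsilon\to0$. ∎

This completes the proofs of Theorems A and B.

## 7. Proof of Theorem C

Rescale the surface $(\Sigma,g)$ so that its boundary has a unit-speed parametrization $\gamma:\mathbb R/2\mathbb Z\to\partial\Sigma$. Write $d_0$ for the distance on $\mathbb R/2\mathbb Z$. We must show that $\mathrm{area}(g)\ge\kappa$.

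Take a fine smooth triangulation on whose boundary edges $\gamma$ is affine, and a piecewise flat metric $g'$ with $g\le g'\le(1+\varepsilon)g$. Put
$$f_t(y)=\min_s\big(d_0(t,s)+d_{g'}(\gamma(s),y)\big).$$
These functions are tame and 1-Lipschitz for $g'$, and $f_t\ge d_g(\gamma(t),\cdot)$. Consequently,
$$f_t(\gamma(s))=d_0(t,s),\qquad f_t+f_{t'}\ge d_0(t,t').$$
These are the only properties of the distance functions used in Lemma 5. We may therefore use the sets $\{f_t<r\}$ and $\{f_t=r\}$ as its balls and spheres.

In each application of Lemma 4, the loop $\alpha+\beta$ is now $\partial\Sigma$, which bounds the mod 2 fundamental chain. So the first part of that proof still joins $a$ to $b$ in $\operatorname{Fr}U$, and $|\operatorname{Fr}U|\ge|\varphi(a)-\varphi(b)|$. Thus Lemma 5 and inequality (3) hold with the constant weight $\omega=2$.

The computation following (3), with the coarea formula, shows that the mean over $t$ of the $g'$-area of $\{f_t<1/2\}$ is at least $\kappa/2$. The sets $\{f_t<1/2\}$ and $\{f_{t+1}<1/2\}$ are disjoint, so $\mathrm{area}(g')\ge\kappa$. Let $\varepsilon\to0$. ∎

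## References

- [An] Y. Antolín, *On Cayley graphs of virtually free groups*, Groups Complex. Cryptol. 3 (2011).
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [Bo] E. Borghini, *A systolic inequality for 2-complexes of maximal cup-length and systolic area of groups*, arXiv:1909.12720.
- [CLZ] L. Chen, X. Li, Y. Zhong, *A Fourier approach to Gromov's filling area conjecture*, arXiv:2609.08251.
- [Du] M. Dunwoody, *Accessibility and groups of cohomological dimension one*, Proc. London Math. Soc. 38 (1979).
- [Gr] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983), 1–147.
- [Gu] L. Guth, *Systolic inequalities and minimal hypersurfaces*, Geom. Funct. Anal. 19 (2010).
- [K+] K. Katz, M. Katz, S. Sabourau, S. Shnider, S. Weinberger, *Relative systoles of relative-essential 2-complexes*, Algebr. Geom. Topol. 11 (2011), 197–217.
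- [KRS] M. Katz, Y. Rudyak, S. Sabourau, *Systoles of 2-complexes, Reeb graph, and Grushko decomposition*, arXiv:math/0602009.
- [Ma] J. Manning, *Geometry of pseudocharacters*, Geom. Topol. 9 (2005).
- [Na] A. Nabutovsky, *Linear bounds for constants in Gromov's systolic inequality and related results*, arXiv:1909.12225.
- [Pa] P. Papasoglu, *Uryson width and volume*, Geom. Funct. Anal. 30 (2020).
- [RS] Y. Rudyak, S. Sabourau, *Systolic invariants of groups and 2-complexes via Grushko decomposition*, Ann. Inst. Fourier 58 (2008), 777–800.
- [St] J. Stallings, *On torsion-free groups with infinitely many ends*, Ann. of Math. 88 (1968).
- [Zu] R. Züst, *Examples of absolutely minimal polyhedral chains in maximum norm spaces*, arXiv:2610.29593.
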